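\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\I}{{\bf 1}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks[4]

\title[Lattice points in a randomly translated convex body]
{On the lattice point discrepancy of a randomly translated convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a smooth convex body of positive curvature in $\R^d$, $d\ge4$.
We show that for almost every $x$, the number of integer points in $x+RK$
differs from the volume by $O(R^{d/2-d/(d^2+1)+\eps})$. The saving over
$d/2$ is asymptotically best possible as $d\to\infty$. For a ball dilated
about a generic interior point the exponent is at least $d/2-1/(d-1)$, and
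it equals this value when $d\ge8$. In particular, Kendall's mean square
exponent $(d-1)/2$ is not in general the almost sure exponent.
\end{abstract}

\maketitle

\section{Introduction and results}\label{S:intro}

Let $d\ge4$, and let $K\subset\R^d$ be a convex body with the origin in its
interior, whose boundary is $C^\infty$ and has positive Gaussian curvature
everywhere. Write
\[
D(R,x)=\#\bigl(\Z^d\cap(x+RK)\bigr)-R^d\operatorname{vol}(K),
\qquad
M(T)=\sup_{0<R\le T}|D(R,x)|.
\]
We take $x$ to be uniformly distributed on $\T^d=\R^d/\Z^d$, so that $M(T)$
is a random variable.

For every $x$, Hlawka \cite{Hlawka} proved that
$D(R,x)=O(R^{d-2+2/(d+1)})$; see \cite{Guo} for an improvement. For
ellipsoids with $d\ge5$ the error is $O(R^{d-2})$ \cite{Gotze}, and this
order is attained by a ball centered at an integer point. A random
translate does much better. The argument of Kendall \cite{Kendall} gives
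\begin{equation}\label{E:Kendall}
\bigl(\E|D(R,x)|^2\bigr)^{1/2}=O\bigl(R^{(d-1)/2}\bigr).
\end{equation}
Higher moments, with and without an average over $R$, are estimated in
\cite{BCGT,CGG}, and mean squares in $R$ for balls with Diophantine centers
in \cite{BB,KS}.

These results leave open the size of the error when one random translation
has to serve for all radii. It is natural to ask whether the exponent in
\eqref{E:Kendall} persists up to $\eps$; the same exponent is conjectured in
the circle problem and for almost every lattice (cf.\ \cite{IKKN,Holmin}).
A second moment argument, recalled in Section \ref{S:proofs}, gives only
$M(T)=O(T^{d/2+\eps})$ almost surely. The exponent $d/2$ also appears in the
metric theorems of Jarn\'ik \cite{Jarnik} on diagonal ellipsoids and of
Schmidt \cite{Schmidt} on lattices, and we know of no smaller one in the
literature for the translates of a general $K$. This paper lowers the
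exponent $d/2$ for every $K$, answers the question above in the negative,
and finds the exact exponent for a generic ball when $d\ge8$.

\begin{thm}\label{T:upper}
For every $\eps>0$ and $T\ge1$,
\[
\E M(T)\le c_1T^{\frac d2-\frac d{d^2+1}+\eps},
\]
where $c_1$ depends only on $K$ and $\eps$.
\end{thm}

By Markov's inequality and the Borel--Cantelli lemma along $T=2^j$, the same
bound holds for $M(T)$ almost surely, with a constant depending on $x$.

\medskip

A saving of about $1/d$ may look like an artifact of the proof, but it is
essentially all that is true. For $|\alpha|<1$ let $B_\alpha$ be the unit
ball with center $\alpha$.

\begin{thm}\label{T:lower}
For almost every $\alpha$ with $|\alpha|<1$, the body $K=B_\alpha$ satisfies
\[
\liminf_{T\to\infty}\frac{\log M(T)}{\log T}\ge\frac d2-\frac1{d-1}
\quad\mbox{almost surely.}
\]
\end{thm}

This exponent exceeds $(d-1)/2$ for every $d\ge4$. The cause is that the
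center $x+R\alpha$ of the dilated ball travels through the torus, and from
time to time passes very close to an integer point. Together, Theorems
\ref{T:upper} and \ref{T:lower} show that the best almost sure exponent
valid for all $K$ is
\[
\frac d2-\frac1d+O\Bigl(\frac1{d^2}\Bigr).
\]

\medskip

For balls in high enough dimension the lower bound is the truth.

\begin{thm}\label{T:ball}
Suppose that $d\ge8$ and $K=B_\alpha$ with $|\alpha|<1$. For every $\eps>0$
and $T\ge1$,
\[
\E M(T)\le c_2T^{\frac d2-\frac1{d-1}+\eps},
\]
where $c_2$ depends only on $d$, $\alpha$ and $\eps$. Consequently, for
almost every $\alpha$,
\[
\lim_{T\to\infty}\frac{\log M(T)}{\log T}=\frac d2-\frac1{d-1}
\quad\mbox{almost surely.}
\]
\end{thm}

We do not close the gap between Theorems \ref{T:upper} and \ref{T:lower} for
general bodies, and we do not determine the exponent when $\alpha=0$.
The three theorems are proved in Section \ref{S:proofs}. Section
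\ref{S:remarks} records some extensions and describes what remains open.

\bigskip
\section{Proofs}\label{S:proofs}

We write $e(t)=e^{2\pi it}$ and $\xi=(\xi',\xi_d)$. Throughout, $T$ is large
and $\eps>0$ is small. Implied constants may depend on $K$ and $\eps$. A
quantity is \emph{negligible} if it is $O(T^{-k})$ for every $k$. Let
$h(\xi)=\max_{y\in K}\xi\cdot y$ be the support function of $K$, and note
that $h(\xi)\asymp|\xi|$.

All three proofs start from the classical expansion of Hlawka \cite{Hlawka}
and Herz \cite{Herz} (see \cite[Section 2]{CGG} for this form).

\begin{prop}\label{T:Herz}
There are smooth functions $a_j$ on $\R^d\setminus\{0\}$, homogeneous of
degree $-(d+1)/2-j$, such that for $|\xi|\ge1$,
\[
\int_Ke(\xi\cdot y)\,dy=\sum_{j=0}^{d-1}\Bigl[a_j(\xi)e(h(\xi))
+\overline{a_j(-\xi)e(h(-\xi))}\Bigr]+O\bigl(|\xi|^{-(3d+1)/2}\bigr).
\]
If $K=B_\alpha$, then $h(\xi)=|\xi|+\alpha\cdot\xi$, the $a_j$ are radial and
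independent of $\alpha$, and $a_0\ne0$.
\end{prop}

Fix a smooth radial probability density $\varphi$ supported in $K$, and put
$\delta=T^{-d}$. Let $\widetilde D(R,\cdot)$ be the convolution of
$D(R,\cdot)$ with $\delta^{-d}\varphi(\cdot/\delta)$. For $T/4\le R\le4T$,
convexity gives
\begin{equation}\label{E:sandwich}
\widetilde D(R-\delta,x)-O(1)\le D(R,x)\le\widetilde D(R+\delta,x)+O(1),
\end{equation}
and Poisson summation with Proposition \ref{T:Herz} gives
\begin{equation}\label{E:expansion}
\frac{\widetilde D(R,x)}{R^{(d-1)/2}}
=2\operatorname{Re}\sum_{j=0}^{d-1}R^{-j}\sum_{n\ne0}
\widehat\varphi(\delta n)a_j(n)e\bigl(n\cdot x+Rh(n)\bigr)+O(T^{-d}).
\end{equation}
Insert a smooth radial dyadic partition of unity. Up to a negligible error,
the $j$th inner sum becomes $\sum_NN^{-(d+1)/2-j}S(R,x)$, where $N$ runs over
the powers of $2$ in $[1,T^{d+1}]$ and
\[
S(R,x)=\sum_{n\in\Z^d}b(n/N)\,e\bigl(n\cdot x+Rh(n)\bigr).
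\]
Here $b$ is supported in $1/2\le|\xi|\le2$. It depends on $j$, $N$ and $T$,
but each of its derivatives is bounded uniformly in these parameters. If
$K=B_\alpha$ then $b$ is radial.

Fix a Schwartz function $\eta$ on $\R$ which vanishes to order $d$ at $0$,
satisfies $|\eta|\ge1$ on $[1/2,3]$, and has Fourier transform supported in
$[-1,1]$. Put
\[
F(R,x)=\eta(R/T)S(R,x),\qquad F^*(x)=\sup_{R\in\R}|F(R,x)|.
\]
Summing over $j$, $N$ and dyadic ranges of radii, we see that for
$\beta\ge0$,
\begin{equation}\label{E:reduction}
\E F^*\ll N^{(d+1)/2}T^\beta\ \mbox{ for all } j,N,T
\quad\Longrightarrow\quad
\E M(T)\ll T^{(d-1)/2+\beta+\eps}.
\end{equation}

We pass from moments to the supremum as Salem and Zygmund \cite{SZ} do. For
fixed $x$ the spectrum of $F(\cdot,x)$ lies in an interval $[-CN,CN]$. By
Bernstein's inequality, $|F(\cdot,x)|\ge F^*(x)/2$ on an interval of length
$\gg1/N$. Hence
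\begin{equation}\label{E:level}
\Prob[F^*>2u]\ll N\,\bigl|\{(R,x)\in\R\times\T^d:|F(R,x)|>u\}\bigr|.
\end{equation}
For $q\ge2$ it follows that
\begin{equation}\label{E:moment}
\E F^*\ll(NT)^{1/q}\|F\|_q,\quad\mbox{where}\quad
\|F\|_q^q=\frac1T\int_\R\int_{\T^d}|F|^q\,dx\,dR.
\end{equation}
Parseval's identity gives $\|F\|_2\ll N^{d/2}$. Thus the choice $q=2$ yields
$\beta=1/2$ in \eqref{E:reduction}, which is the exponent $d/2$ mentioned in
the introduction.

\medskip

The proof of Theorem \ref{T:upper} uses instead the exponent
\[
p=\frac{2(d+1)}{d-1}
\]
and the decoupling theorem of Bourgain and Demeter for the cone
\cite[Theorem 1.2]{BD}. (Cone decoupling is applied in a different way to
the circle problem in \cite{LY}.) After a linear change of variables the
theorem reads as follows.

\begin{prop}\label{T:BD}
Let $A,L\ge1$, and let $Z$ be an $(AL)^{-1}$-separated subset of the ball of
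radius $A$ about $0$ in $\R^{d-1}$. For $z\in Z$, suppose that
$f_z\in L^p(\R^{d+1})$ has spectrum in
\[
\bigl\{(r\zeta,r,\sigma):A^{-1}\le r\le A,\ |\zeta-z|\le A/L,\
\bigl|\sigma-r|\zeta|^2\bigr|\le A/L^2\bigr\}.
\]
Then
$\|\sum_zf_z\|_{L^p}\le C(A,\eps)L^\eps(\sum_z\|f_z\|_{L^p}^2)^{1/2}$.
\end{prop}

We need this inequality for the cone $\sigma=h(\xi)$. The extension is an
iteration due to Pramanik and Seeger \cite{PS}, which we include. The
function $g(\zeta)=h(\zeta,1)$ is smooth and has positive definite Hessian.
For a dyadic cube $Q\subset[-4,4]^{d-1}$ of side $\ell\le1$, put
\[
\Gamma_Q=\bigl\{(r\zeta,r,\sigma):(8d)^{-1}\le r\le4,\ \zeta\in3Q,\
|\sigma-rg(\zeta)|\le\ell^2\bigr\}.
\]

\begin{prop}\label{T:cone}
Let $Q$ range over these cubes of a fixed side $\phi$, and suppose that
$f_Q\in L^p(\R^{d+1})$ has spectrum in $\Gamma_Q$. Then
$\|\sum_Qf_Q\|_{L^p}\ll\phi^{-\eps}(\sum_Q\|f_Q\|_{L^p}^2)^{1/2}$.
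\end{prop}

\begin{proof}
Let $L$ be a power of $2$, and let $Q$ have center $z$ and side
$\ell\le L^{-2}$. With $\Theta=(\frac12\nabla^2g(z))^{1/2}$, apply the linear
map
\[
(r\zeta,r,\sigma)\mapsto\Bigl(\frac{r\Theta(\zeta-z)}\ell,\ r,\
\frac{\sigma-rg(z)-r\nabla g(z)\cdot(\zeta-z)}{\ell^2}\Bigr).
\]
By Taylor's formula, the sets $\Gamma_{Q'}$ for the subcubes $Q'\subset Q$ of
side $\ell/L$ are carried into sets as in Proposition \ref{T:BD}, with $A$
depending only on $g$. Choose $L$ so large that
$C(A,\eps/2)\le L^{\eps/2}$. Passing from $Q$ to its subcubes then costs a
factor $L^\eps$. Since $\Gamma_{Q'}\subset\Gamma_Q$, this step may be
iterated down to side $\phi$. We begin with $O_L(1)$ cubes, which are
separated by the triangle inequality.
\end{proof}

The main estimate is the following. The parameter $w$ will be chosen
differently in Theorems \ref{T:upper} and \ref{T:ball}.

\begin{prop}\label{T:main}
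If $4\le w\le T^{1/(2d+2)}$ and $w^{d-1}\le N\le T^{d+1}$, then
\[
\E F^*\ll T^\eps N^{(d+1)/2}(T/w^2)^{1/p}.
\]
\end{prop}

\begin{proof}
After a finite partition of unity and a signed permutation of the
coordinates, we may assume that $|\xi_i|\le2\xi_d$ for all $i$ on the support
of $b$. Let $\phi$ be the power of $2$ with
\[
2\le\frac{\phi}{\max\{1/(Nw),\ w/T\}}<4.
\]
Then $\phi\le1$ and $\phi^2\ge4/(NT)$. Take a smooth partition of unity
$\chi_Q$ at scale $\phi$, with $\chi_Q$ supported in $2Q$. Define $S_Q$ and
$F_Q$ by inserting the factor $\chi_Q(n'/n_d)$ in $S$ and $F$.

The spectrum of $F_Q$, divided by $N$, is a compact subset of the interior of
$\Gamma_Q$. Multiply each $F_Q$ by $\omega(x/Y)$, where $\omega$ is a nonzero
Schwartz function with compact spectrum, apply Proposition \ref{T:cone}, and
let $Y\to\infty$. Together with H\"older's inequality this gives
\[
\|F\|_p^2\ll T^\eps\sum_Q\|F_Q\|_p^2
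\le T^\eps\Bigl(\sum_Q\|F_Q\|_2^2\Bigr)^{2/p}
\Bigl(\sum_Q\|F_Q\|_\infty^2\Bigr)^{1-2/p}.
\]
By Parseval's identity, $\sum_Q\|F_Q\|_2^2\ll N^d$. We claim that
\begin{equation}\label{E:claim}
\sum_Q\|F_Q\|_\infty^2\ll N^{d+1}w^{1-d}.
\end{equation}
Since $1/2-1/p=1/(d+1)$, the claim implies
$\|F\|_p\ll T^\eps N^{(d+1)/2-1/p}w^{-2/p}$, and then \eqref{E:moment}
completes the proof.

\medskip

Suppose first that $N\le T/w^2$, so that $\phi\asymp1/(Nw)$. Bound
$\|F_Q\|_\infty$ by the number of terms in $S_Q$. Up to a constant, the left
side of \eqref{E:claim} is then at most the number of pairs $n,m$ with
$|n|,|m|\le2N$, $n_d,m_d\asymp N$, and
\[
|n_im_d-m_in_d|\ll\phi N^2\qquad(1\le i<d).
\]
Fix $n_d$ and $m_d$, with greatest common divisor $s$. Each integer
$n_im_d-m_in_d$ is a multiple of $s$, and each value is taken $O(s)$ times.
So there are $O(s+\phi N^2)$ choices of $(n_i,m_i)$, and the number of pairs
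is
\[
\ll N^2(\phi N^2)^{d-1}+\sum_{s\le2N}(N/s)^2s^{d-1}\ll N^{d+1}w^{1-d}+N^d.
\]
As $N\ge w^{d-1}$, this proves \eqref{E:claim}.

\medskip

Now suppose that $N>T/w^2$, so that $\phi\asymp w/T$. We may assume that
$0<|R|\le T^{1+\eps}$, since otherwise $F_Q$ is negligible. Let $z$ be the
center of $Q$. By Poisson summation,
$S_Q(R,x)=\sum_{m\in\Z^d}\mathcal K(x+m)$, where
\[
\mathcal K(y)=\int b(\xi/N)\chi_Q(\xi'/\xi_d)
\,e\bigl(y\cdot\xi+Rh(\xi)\bigr)\,d\xi.
\]
Substitute $\xi=Nr(z+\phi v,1)$ and put $u=y+R\nabla h(z,1)$. By Euler's
relation,
\[
\mathcal K(y)=N^d\phi^{d-1}\iint c(r,v)\,
e\Bigl(Nr\bigl[u\cdot(z,1)+\phi u'\cdot v+R\phi^2G(v)\bigr]\Bigr)\,dv\,dr,
\]
with $G(v)=\phi^{-2}[g(z+\phi v)-g(z)-\phi\nabla g(z)\cdot v]$. The amplitude
$c$ is supported where $r\asymp1$ and $|v|\ll1$. On this set all derivatives
of $c$ and $G$ are uniformly bounded, and $\nabla^2G$ is uniformly positive
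definite. Stationary phase in $v$ gives
\[
|\mathcal K(y)|\ll N^d(N|R|)^{-(d-1)/2}.
\]
Since $NT\phi^2\ge1$, integration by parts in the variables $(rv,r)$ gives,
for every $k$,
\[
|\mathcal K(y)|\ll_kN^d\bigl(1+T^{-\eps}|u|_Q\bigr)^{-k},
\quad\mbox{where}\quad
|u|_Q=\frac{|u'|}{T\phi}+\frac{|u\cdot(z,1)|}{T\phi^2}\gg\frac{|u|}w.
\]
The terms with $|u|_Q>T^{2\eps}$ therefore have a negligible sum. The number
of other terms is at most
\[
m_Q=\#\{l\in\Z^d:|l|_Q\le2T^{2\eps}\}.
\]
Because $\eta$ vanishes to order $d$ at $0$, we obtain
\begin{equation}\label{E:sup}
\|F_Q\|_\infty\ll N^d(NT)^{-(d-1)/2}m_Q.
\end{equation}

A vector $l$ counted by $m_Q$ satisfies $|l|\ll wT^{2\eps}$ and
$|l'\cdot z+l_d|\ll w^2T^{2\eps-1}$. In particular $l'$ determines $l$, so
$m_Q\ll(wT^{2\eps})^{d-1}$. A given $l\ne0$ has $l'\ne0$, and is therefore
counted for a proportion $O(w^2T^{2\eps-1})$ of the cubes. The average of
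$m_Q^2$ over $Q$ is thus
\[
\ll1+(wT^{2\eps})^{2d-1}w^2T^{2\eps-1}\ll1,
\]
by the upper bound on $w$. There are $O((T/w)^{d-1})$ cubes, so
\eqref{E:sup} implies \eqref{E:claim}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:upper}]
Take $w=T^{1/(d^2+1)}$, for which
\[
(T/w^2)^{1/p}=w^{(d-1)^2/2}=T^{\frac12-\frac d{d^2+1}}.
\]
If $N\ge w^{d-1}$, apply Proposition \ref{T:main}. If $N<w^{d-1}$, use the
trivial bound $F^*\ll N^d\le N^{(d+1)/2}w^{(d-1)^2/2}$. The theorem follows
from \eqref{E:reduction}.
\end{proof}

\medskip

For a ball, the frequencies $|n|$ with $|n|\asymp N$ take only $O(N^2)$
values. To exploit this we use the following case of a theorem of Robert and
Sargos \cite[Theorem 2]{RS}.

\begin{prop}\label{T:RS}
For $X\ge2$ and $\gamma>0$, the number of quadruples of integers in $(X,2X]$
with
\[
\bigl|\sqrt{k_1}+\sqrt{k_2}-\sqrt{k_3}-\sqrt{k_4}\bigr|\le\gamma\sqrt X
\]
is $O_\eps(X^{2+\eps}+\gamma X^{4+\eps})$.
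\end{prop}

Suppose that $N^3\le T$ and that $f(R)=\sum_{k\asymp N^2}v_ke(R\sqrt k)$. The
frequencies of $f$ are $\gg1/N$ apart, so the mean value theorem for
exponential sums gives
\begin{equation}\label{E:L2}
\frac1T\int_T^{2T}|f|^2\,dR\asymp\frac1T\int_\R|\eta(R/T)f|^2\,dR
\asymp\sum_k|v_k|^2.
\end{equation}
The Fourier transform of $|\eta|^4$ is supported in $[-4,4]$. Splitting $k$
into $O(1)$ dyadic ranges and applying Proposition \ref{T:RS} with
$\gamma\asymp1/(NT)$, we also get
\begin{equation}\label{E:L4}
\frac1T\int_\R|\eta(R/T)f|^4\,dR\ll N^{4+\eps}\max_k|v_k|^4.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:lower}]
Fix $a<1$. All estimates will be uniform for $|\alpha|\le a$, and we use a
single $\varphi$ for all these bodies. Put
\[
\rho=T^{-\eps},\qquad N=(\rho^{d+2}T)^{1/(d-1)},\qquad H=N^{(d-3)/2},
\]
so that $N^3\le T$. Fix a smooth nonzero function $\psi\ge0$ supported in
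$[1,2]$. For $y\in\R^d$ define
\[
V(R;y,\alpha)=\sum_n\psi\Bigl(\frac{|n|+\alpha\cdot n}N\Bigr)
\frac{\widehat\varphi(\delta n)}{|n|^{(d+1)/2}}\,
e\Bigl(\frac{n\cdot y}N+R|n|\Bigr).
\]

We first show that if $T\le R\le2T$ and $x+R\alpha\equiv y/N\pmod{\Z^d}$,
then
\begin{equation}\label{E:test}
|V(R;y,\alpha)|\ll T^{-(d-1)/2}M(4T)+1.
\end{equation}
Let $\kappa$ be the Schwartz function with
$\int\kappa(r)e(r\sigma)\,dr=\psi(\sigma)$. Let $\chi$ be smooth, supported
in $[1/2,3]$, and equal to $1$ on $[3/4,5/2]$. Evaluate \eqref{E:expansion}
at $R+r$, multiply by $N\kappa(Nr)\chi((R+r)/T)$, and integrate in $r$. By
\eqref{E:sandwich}, the left side is bounded by a constant times the right
side of \eqref{E:test}. The terms with $j=0$ give a fixed nonzero multiple of
$V(R;y,\alpha)$ and a negligible error; the conjugate terms disappear because
$\psi$ vanishes on the negative axis. After integration by parts, the terms
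with $j\ge1$ contribute
\[
\ll T^{-1}\sum_{n\ne0}|n|^{-(d+3)/2}(1+|n|/N)^{-d}\ll H/T\le1.
\]
This proves \eqref{E:test}.

\medskip

Next we find many radii at which $V$ is large. Grouping terms according to
$k=|n|^2$ puts $V$ in the form $\sum_{k\asymp N^2}v_ke(R\sqrt k)$. An integer
$k$ has at most $k^{d/2-1+o(1)}$ representations as a sum of $d$ squares, so
$|v_k|\le T^{o(1)}H/N$. The same is true for each partial derivative of $V$
in $(y,\alpha)$. Let $W(R)$ be the Lipschitz constant of $V(R;\cdot,\cdot)$
on $\{|y|\le1,\ |\alpha|\le a\}$. By Sobolev's inequality and \eqref{E:L2},
\begin{equation}\label{E:Lip}
\frac1T\int_T^{2T}W(R)^2\,dR\le T^{o(1)}H^2.
\end{equation}

Fix $\alpha_0$ with $|\alpha_0|\le a$. The coefficients $v_k$ of
$V(R;0,\alpha_0)$ are nonnegative and have sum $\gg N^{(d-1)/2}$. Hence
$\sum v_k^2\gg H^2$ by the Cauchy--Schwarz inequality. By \eqref{E:L2},
\eqref{E:L4} and the Paley--Zygmund inequality, there is a constant $c>0$
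such that $|V(R;0,\alpha_0)|\ge cH$ on a subset of $[T,2T]$ of measure
$T^{1-o(1)}$. By \eqref{E:Lip}, the set where $\rho W(R)>cH/4$ has measure at
most $\rho^2T^{1+o(1)}$. So there is a set $\mathcal G\subset[T,2T]$,
depending on $\alpha_0$, with $|\mathcal G|\ge\rho T$ and
\begin{equation}\label{E:good}
|V(R;y,\alpha)|\ge cH/2\quad\mbox{if}\quad
R\in\mathcal G,\ |y|\le\rho,\ |\alpha-\alpha_0|\le\rho,\ |\alpha|\le a.
\end{equation}

\medskip

It remains to show that the center comes close to an integer point at one of
these radii. Let $U\subset\T^d$ be the ball of radius $\rho/N$ about $0$, and
put
\[
Z=\int_{\mathcal G}\I_U(x+R\alpha)\,dR.
\]
For each $\alpha$ we have $\E Z=|U||\mathcal G|$ and
\[
\operatorname{Var}Z=\sum_{n\ne0}\bigl|\widehat{\I_U}(n)\bigr|^2
\bigl|\widehat{\I_{\mathcal G}}(n\cdot\alpha)\bigr|^2.
\]
If $\alpha$ is uniform on the ball $|\alpha-\alpha_0|\le\rho$, then
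$n\cdot\alpha$ has density $O(1/(\rho|n|))$. By Plancherel's theorem the
average of $|\widehat{\I_{\mathcal G}}(n\cdot\alpha)|^2$ is
$O(|\mathcal G|/(\rho|n|))$. Moreover,
\[
\sum_{n\ne0}\frac{|\widehat{\I_U}(n)|^2}{|n|}
\le|U|^2\sum_{0<|n|\le N/\rho}\frac1{|n|}+\frac{\rho|U|}N\ll\frac{\rho|U|}N.
\]
The average of $\operatorname{Var}Z$ is therefore $O(|U||\mathcal G|/N)$. By
Chebyshev's inequality, the proportion of pairs $(\alpha,x)$ with $Z=0$ is
\[
\ll\frac1{N|U||\mathcal G|}\ll\frac{N^{d-1}}{\rho^{d+1}T}=\rho.
\]

Cover $\{|\alpha|\le a\}$ by $O(\rho^{-d})$ such balls. By \eqref{E:test} and
\eqref{E:good}, outside a set of pairs $(\alpha,x)$ of measure
$O(T^{-\eps})$,
\[
M(4T)\gg T^{(d-1)/2}H\ge T^{\frac d2-\frac1{d-1}-(d+2)\eps}.
\]
Apply the Borel--Cantelli lemma along $T=2^j$, and use the monotonicity of
$M$ and Fubini's theorem. Letting $\eps\to0$ and $a\to1$ along sequences
finishes the proof.
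\end{proof}

\medskip

In the proof of Theorem \ref{T:ball}, the low frequencies are handled by
splitting a theta function according to the Diophantine type of its argument,
in the manner of Bourgain \cite{Bourgain}. We need one more counting
estimate. Here $\|t\|$ is the distance from $t\in\R$ to $\Z$.

\begin{prop}\label{T:nu}
Suppose that $d\ge5$, $L\ge1$ and $\Delta>0$. Let $\nu(y)$ be the number of
positive integers $q<2L$ with $\|qy_i\|\le\Delta$ for $i=1,\dots,d$. Then
\[
\int_{\T^d}\nu(y)^4\,dy\ll L\Delta^d+L^4\Delta^{2d}.
\]
\end{prop}

\begin{proof}
We may assume that $\Delta\le1$. The integral equals the sum of $\mu^d$ over
$q_1,\dots,q_4<2L$, where $\mu$ is the measure of the set of $t\in\T$ with
all $\|q_jt\|\le\Delta$. Suppose that $q_1$ is the largest of the $q_j$, and
let $s$ be their greatest common divisor. We claim that
$\mu\ll\Delta^2+\Delta s/q_1$.

The substitution $t\mapsto st$ reduces the claim to the case $s=1$. Each
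admissible $t$ is then within $\Delta/q_1$ of a fraction $a/q_1$ with
$\|aq_j/q_1\|\le2\Delta$ for $j=2,3,4$. The points $(aq_j/q_1)_{j=2,3,4}$
form a subgroup of $\T^3$ of order $q_1$. Fixing the coordinates one at a
time shows that the number of such $a$ is at most
$\prod_{j=1}^3(1+4\Delta o_j)$, for positive integers with $o_1o_2o_3=q_1$.
This product is $O(1+\Delta q_1)$, which proves the claim.

Finally, the sum of $(s/q_1)^d$ over all such quadruples is at most
$\sum_{s<2L}\sum_{l\ge1}l^{3-d}\ll L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:ball}]
Put $N_0=T^{1/(d-1)}$ and $\Lambda=N^{(d+1)/2}N_0^{(d-3)/2}$. By
\eqref{E:reduction} it suffices to show that $\E F^*\ll T^{O(\eps)}\Lambda$.
For $N\ge N_0^2$ this is Proposition \ref{T:main} with $w=T^{2/(d-1)^2}$.
That choice is admissible for $d\ge7$, and it gives $w^{d-1}=N_0^2$ and
$(T/w^2)^{1/p}=N_0^{(d-3)/2}$. Assume from now on that $N<N_0^2$, so that
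$N^3\le T$.

Let
\[
\theta(\tau,y)=\sum_{n\in\Z^d}e^{-\pi|n|^2/N^2}e(\tau|n|^2+n\cdot y).
\]
Since $b$ is radial, there are coefficients $c_k=O(1)$ such that
\begin{equation}\label{E:theta}
F(R,x)=\eta(R/T)\sum_{N^2/4\le k\le4N^2}c_k\,e(R\sqrt k)
\int_0^1\theta(\tau,y)e(-k\tau)\,d\tau,
\end{equation}
where $y=x+R\alpha$. The map $(R,x)\mapsto(R,y)$ preserves measure, so norms
may be computed in the variables $(R,y)$.

By Dirichlet's theorem, write each $\tau$ measurably as $a/q+\sigma$, with
$(a,q)=1$, $q\le N$ and $|\sigma|\le1/(qN)$. Put
$\lambda(\tau)=q(1+N^2|\sigma|)$, which lies in $[1,2N]$. Split each
coordinate of $n$ into residue classes modulo $q$ and apply Poisson
summation. Since the resulting Gauss sums have modulus at most $\sqrt{2q}$,
we get the standard bound
\begin{equation}\label{E:Gauss}
|\theta(\tau,y)|\ll N^d\lambda^{-d/2}\sum_{m\in\Z^d}
\exp\bigl(-cN^2|qy-m|^2/\lambda^2\bigr)\ll N^d\lambda^{-d/2}.
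\end{equation}
For a power of two $L\le2N$, let $E_L=\{\tau:L\le\lambda(\tau)<2L\}$. The
part of $E_L$ with a given denominator $q$ has measure $O(L/N^2)$, and so
$|E_L|\ll L^2/N^2$. Define $F_L$ by restricting the integral in
\eqref{E:theta} to $E_L$. Then $F=\sum_LF_L$, with $J=O(\log T)$ terms. We
estimate $F_L$ in three norms.

For each $\tau$ we have $\int_{\T^d}|\theta(\tau,y)|^2\,dy\ll N^d$. By
\eqref{E:L2} and Bessel's inequality, $\|F_L\|_2^2\ll N^{d-2}L^2$. That is,
\begin{equation}\label{E:two}
NT\|F_L\|_2^2\ll\Lambda^2(LN_0/N)^2.
\end{equation}
The Cauchy--Schwarz inequality in $k$, Bessel's inequality and
\eqref{E:Gauss} give
\begin{equation}\label{E:infty}
\|F_L\|_\infty\ll N^dL^{1-d/2}.
\end{equation}
For the third estimate take $\Delta=T^\eps L/N$ in Proposition \ref{T:nu}. By
\eqref{E:Gauss}, up to a negligible error,
\[
\int_{E_L}|\theta(\tau,y)|\,d\tau\ll N^{d-2}L^{1-d/2}\nu(y).
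\]
Then \eqref{E:L4} and Proposition \ref{T:nu} give
$\|F_L\|_4^4\ll T^{O(\eps)}(N^{3d-4}L^{5-d}+N^{2d-4}L^8)$. That is,
\begin{equation}\label{E:four}
NT\|F_L\|_4^4\ll T^{O(\eps)}\Lambda^4
\biggl[\Bigl(\frac N{LN_0}\Bigr)^{d-5}+\frac{L^8}{N^5N_0^{d-5}}\biggr].
\end{equation}

If $L\ge N^{3/4}$, we use \eqref{E:infty}. Since $N_0\ge N^{1/2}$ and
$d\ge8$,
\[
\|F_L\|_\infty\ll N^{(5d+6)/8}\le N^{(3d-1)/4}\le\Lambda.
\]
If $L\le N/N_0$, the right side of \eqref{E:two} is at most $\Lambda^2$. If
$N/N_0<L<N^{3/4}$, both terms in the bracket in \eqref{E:four} are at most
$1$, because $L^8\le N^6$ and $N_0^{d-5}\ge N$.

Wherever $|F|>u$, some $|F_L|$ exceeds $u/J$. So \eqref{E:level} and
Chebyshev's inequality show that, for a large constant $C$,
\[
\Prob[F^*>2u]\ll T^{O(\eps)}(\Lambda/u)^2\qquad\mbox{for all }u\ge CJ\Lambda.
\]
Integrating in $u$ gives $\E F^*\ll T^{O(\eps)}\Lambda$, as required. The
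almost sure statement follows from the Borel--Cantelli lemma and Theorem
\ref{T:lower}.
\end{proof}

\bigskip
\section{Extensions and additional remarks}\label{S:remarks}

\subsection{Other lattices and ellipsoids}

The hypotheses on $K$ are preserved by invertible linear maps. Theorem
\ref{T:upper} therefore holds with any lattice in place of $\Z^d$, and no
Diophantine condition is needed.

Theorem \ref{T:lower} extends to $K=\alpha+\mathcal E$, for almost every
$\alpha$ in the interior of $\mathcal E$, whenever $\mathcal E$ is an
ellipsoid whose support function is the square root of an integer-valued
quadratic form. That form takes the place of $|n|^2$ in the proof. The only
arithmetic property used is that it represents each $k$ at most
$k^{d/2-1+o(1)}$ times.

\subsection{Sparse sets of radii}

If $(R_j)$ is a fixed lacunary sequence, then \eqref{E:Kendall} and the
Borel--Cantelli lemma give $D(R_j,x)=O(R_j^{(d-1)/2+\eps})$ almost surely.
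The radii found in the proof of Theorem \ref{T:lower} depend on $x$, and are
rare enough to be invisible in \eqref{E:Kendall}.

\subsection{The remaining gap}

The exponents in Theorems \ref{T:upper} and \ref{T:lower} differ by
\[
\frac{d+1}{(d-1)(d^2+1)}.
\]
For $d=4$ they are $30/17$ and $5/3$. We do not know whether the exponent
$d/2-1/(d-1)$ is admissible for every $K$, or for balls when $4\le d\le7$.
For $d\ge7$ and arbitrary $K$, Proposition \ref{T:main} and the trivial bound
already give this exponent for all frequencies outside the range
\[
T^{(d-3)/(d-1)^2}<N<T^{2/(d-1)},
\]
so the question concerns only these short sums.

Finally, the proof of Theorem \ref{T:lower} depends on the motion of the
center. It gives no lower bound for the concentric balls $x+RB_0$, for which
the almost sure exponent may well be $(d-1)/2$.

\end{document}
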